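# Microscopic derivation of the Wulff and Winterbottom shapes in three dimensions without a reference lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ particles that move freely in $\mathbb R^3$ and interact through a radial pair potential: the Heitmann–Radin sticky potential with a weak attractive tail, made of a London term and a Kac term of long but fixed range. For an open set of parameters we prove that ground states are asymptotically single crystals. After a rigid motion, and up to $o(N)$ particles, they consist of the sites of the hexagonal close packing inside a dilated Wulff shape. The ground-state energy is determined up to $o(N^{2/3})$. On a lattice-matched substrate in the dewetting regime, ground states continue the lattice of the substrate and converge to the Winterbottom shape. No lattice is prescribed for the particles, and no angular or many-body interaction is used.

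## 1. Introduction

According to Wulff [26], a crystal with surface tension $\varphi$ takes at equilibrium the shape
$$W:=\{z\in\mathbb R^3:\ z\cdot\nu\le\varphi(\nu)\text{ for all }\nu\in\mathbb S^2\}.\tag{1.1}$$
According to Winterbottom [25], on a flat substrate with adhesion coefficient $\tau$ this shape is truncated by the plane $\{z_3=-\tau\}$. To derive these constructions from interacting particles one must show that the particles order locally, that they form one crystal rather than many grains, and that this crystal has the predicted shape.

In the plane, Heitmann and Radin [16] proved that ground states of sticky discs lie on a triangular lattice, and Au Yeung, Friesecke and Schmidt [3] deduced the Wulff shape. Theil [24] found the ground-state energy per particle for a class of soft potentials. Piovano and Velčić [22, 23] derived the Winterbottom shape for sticky discs on a substrate, assuming that the discs occupy a prescribed lattice. Friedrich, Kreutz and Stefanelli [12] avoided this assumption in a planar model whose three-body terms favor the square lattice.

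Much less is known in three dimensions; see the review [5]. Flatley and Theil [8] obtained the energy per particle of the face-centered cubic (fcc) lattice with the help of a three-body potential. Cicalese, Kreutz and Leonardi [7] computed the Wulff shapes of sticky spheres confined to the fcc lattice or to the hexagonal close packing (hcp). Kubin and Ponsiglione [20] found the macroscopic shape of hard spheres with Riesz attraction, without identifying a crystal structure. Kreutz and Ziereis [19] extended the polycrystal limit of [11] to all dimensions, for cell energies that are assumed to be minimal exactly on patches of a given lattice and to make non-lattice neighborhoods unfavorable.

Here we carry out all three steps in $\mathbb R^3$ for the pair potential
$$V(z):=v_{\rm HR}(|z|)-\varepsilon|z|^{-6}-\sqrt2\,a\,\kappa^3K(\kappa z),\qquad 
v_{\rm HR}(r):=\begin{cases}+\infty,&r<1,\\-1,&r=1,\\0,&r>1.\end{cases}\tag{1.2}$$
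The last term is a radial Kac attraction [17]. We take $\varepsilon$ small, $a$ large and $a\kappa$ small, and keep all parameters fixed as $N\to\infty$. The potential can be uniformly as close to $v_{\rm HR}$ as we wish, and it has a single well if $K$ is radially nonincreasing.

There are three results. Theorem 2.1 bounds the number of particles without an exact hcp neighborhood by the excess energy. Theorem 2.2, the main result, shows that ground states are asymptotically single crystals of Wulff shape. Theorem 2.3 gives epitaxy and the Winterbottom shape on a substrate. To our knowledge, the last two are the first results of this kind for a radial pair potential in three dimensions.

The main obstacle is that a polycrystal could lower its surface energy by turning a favorable face of each grain outwards. Neither the optimal surfaces nor the optimal grain boundaries of sticky spheres are known, so their energies cannot be compared by computation. Instead we use the local inequality behind the proof of the Kepler conjecture [13] to attach a partition of unity to every packing. It shows that the Kac term charges an amount of order $a$ for each badly packed particle, while its contribution to the anisotropy vanishes with $a\kappa$. Grain boundaries therefore cost much more than the anisotropy can return. An isoperimetric inequality for polycrystals (Lemma 7.1) then excludes them.

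We borrow the description of grains by Caccioppoli partitions from [11, 19] and the blow-up method from [10]. The boundary-value and tiling construction of Section 6 is standard in homogenization; compare [11]. Lemma 5.1 is a familiar fact on nonlocal perimeters, see [1]. Stackings are compared by Poisson summation in the spirit of [4].

The results have some limitations. The Kac term is essential to the proof, which does not cover pure sticky spheres or the Lennard-Jones potential. The surface tension is given by a variational formula, and $W$ is close to a ball. We also rely on two computer-assisted theorems on sphere packings, which are stated in the Appendix.

### 1.1. Paper organization

Section 2 contains the model and the main theorems. Section 3 proves the local energy estimates and Theorem 2.1. Sections 4, 5 and 6 treat compactness, the lower bound and the upper bound. Theorems 2.2 and 2.3 are proved in Section 7. The Appendix collects the facts on sphere packings that we use.

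## 2. Mathematical setting and main results

### 2.1. Configurations and energies

A *packing* is a set $X\subset\mathbb R^3$ whose points have mutual distances at least $1$. It is *saturated* if no point can be added. The *neighbors* of $x\in X$ are the particles at distance exactly $1$, and their number is $\deg x\le12$.

Let $\mathcal L\ni0$ be the triangular lattice of side $1$ in the plane $\Pi:=\{z_3=0\}$, let $t_0$ be the center of one of its triangles, and let $h_0:=\sqrt{2/3}$. A *Barlow packing* is a congruent copy of
$$\bigcup_{q\in\mathbb Z}(\mathcal L+c_qt_0+qh_0e_3),\qquad c_q\in\{-1,0,1\},\quad c_{q+1}\ne c_q .$$
Two layers are *aligned* if they have the same $c_q$. Layer $q$ is *hexagonal* if $c_{q-1}=c_{q+1}$, and *cubic* otherwise. The neighbors of its particles form the *hcp pattern* in the first case and the *fcc pattern* in the second.

The hexagonal close packing $\Lambda$ has $c_q=0$ for even $q$ and $c_q=1$ for odd $q$. Its density is $\rho:=\sqrt2$, and every point of space is within distance $1/\sqrt2$ of it. Its isometry group is transitive, and the stabilizer of a site fixes no other point of space.

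Fix a radial $K\in C^2(\mathbb R^3)$, supported in the unit ball, with $K\ge0$ and $\int K=1$. Write $K_\kappa(z):=\kappa^3K(\kappa z)$. The energy of a finite packing and its excess energy are
$$\mathcal V(X):=\sum_{\{x,y\}\subset X}V(x-y),\qquad F(X):=\mathcal V(X)-e_\Lambda\#X,\qquad e_\Lambda:=\frac12\sum_{y\in\Lambda\setminus\{0\}}V(y).$$
Thus $F(X)=\sum_{x\in X}(s(x)+ak(x))$, with the site energies
$$s(x):=\frac{12-\deg x}{2}+\frac\varepsilon2u(x),\qquad u(x):=\sum_{y\in\Lambda\setminus\{0\}}|y|^{-6}-\sum_{y\in X\setminus\{x\}}|x-y|^{-6},$$
$$k(x):=\frac1\rho\Big(\sum_{y\in\Lambda}K_\kappa(y)-\sum_{y\in X}K_\kappa(x-y)\Big).$$

The *substrate* is the fixed set $S:=\Lambda\cap\{z_3\le0\}$. A *film* is a finite set $X\subset\{z_3>0\}$ such that $X\cup S$ is a packing. Film particles interact with $S$ through (1.2) with $a$ replaced by $\theta a$, where $\theta\in(0,1)$. Let $U(x)$ be the sum of these interactions for the particle $x$. We set
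$$\mathcal V_\theta(X):=\mathcal V(X)+\sum_{x\in X}U(x),\qquad F_\theta(X):=F(X)+\sum_{x\in X}U(x).$$

The constants $c,C>0$ may depend on $\varepsilon$, $K$ and $\theta$, but **never on $a$ or $\kappa$**. Constants $C_*$ may depend on all the parameters.

### 2.2. Defects and grains

Let $r_0:=r_*+10$, where $r_*$ is the absolute constant of Theorem A.1. A particle $x\in X$ is *regular* if $X$ coincides on $B(x,r_0)$ with a congruent copy $\Lambda_x$ of $\Lambda$. The other particles are the *defects*, and they form the set $\partial X$. A copy of $\Lambda$ is determined by one site and its neighbors. Hence regular particles at distance at most $5$ have the same $\Lambda_x$.

For $\eta\in(0,1/5)$, a particle $x$ is *$\eta$-good* if some fcc or hcp pattern centered at $x$ has each of its twelve points within distance $\eta$ of a particle. Otherwise $x$ is *$\eta$-bad*. Bad particles are defects.

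Let $Z:=\{\operatorname{dist}(\cdot,\partial X)\le2\}$. Outside $Z$, the conditions $\operatorname{dist}(\cdot,X)\le2$ and $\operatorname{dist}(\cdot,X)<1$ are equivalent. So each component of $\mathbb R^3\setminus Z$ is of one of two kinds. Either no particle is within distance $2$ of its points, or $X$ coincides within distance $2$ of its points with one copy $\Lambda'$ of $\Lambda$. The union of the components with the same $\Lambda'$ is the *grain* with lattice $\Lambda'$. In particular,
$$x\text{ regular},\ \ y\in X\cup\Lambda_x,\ \ [x,y]\cap Z=\emptyset\quad\Longrightarrow\quad y\in X\text{ is regular and }\Lambda_y=\Lambda_x.\tag{2.1}$$

Every copy of $\Lambda$ has the form $R\Lambda+b$ with $R\in SO(3)$. Its *orientation* $\omega$ is the class of $R$ modulo the finite group of rotations that map $\Lambda$ to a translate of itself. The orientation is determined by the hexagon formed by the six bond vectors within a layer. Orientations form a compact manifold $\mathcal O$ with the metric $d(\omega,\omega'):=\min\|R-R'\|\le2$, where the minimum is over representatives and $\|\cdot\|$ is the operator norm.

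### 2.3. Setting with Radon measures

A sequence $(X_n,\ell_n)$ of finite packings and scales $\ell_n\to\infty$ is *admissible* if $\#X_n=O(\ell_n^3)$ and $\#\partial X_n=O(\ell_n^2)$. For a function $\alpha$ on the particles we write
$$[\alpha]:=\lim_{n\to\infty}\ell_n^{-2}\sum_{x\in X_n}\alpha(x)\,\delta_{x/\ell_n}$$
for the vague limit. All such measures used below are locally bounded, and we pass to subsequences without mention so that the limits exist. We set
$$\beta:=[1_{\partial X}],\qquad\lambda:=[s+ak],\qquad\lambda_\theta:=\lambda+[U],$$
the last one for films. Since $|U(x)|\le C_*(1+x_3)^{-3}$, we have $[|U|]\le C_*\mathcal H^2\llcorner\Pi$.

### 2.4. Continuum setting

An admissible sequence is *flat with normal $\nu$* if there are translates $\Lambda_n$ of $\Lambda$ and an open unit cube $Q$, centered at $0$ with a face orthogonal to $\nu$, such that:

- $X_n$ and $\Lambda_n\cap\{z\cdot\nu<0\}$ differ in $o(\ell_n^3)$ points of $\ell_nQ$;
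- on $Q$, the measure $\beta$ is bounded by a multiple of $\mathcal H^2\llcorner\nu^\perp$.

The *surface tension* and its short-range part are
$$\varphi(\nu):=\inf\lambda(Q),\qquad\varphi_0(\nu):=\inf\,[s](Q),$$
where the infima run over flat sequences with normal $\nu$. These definitions allow arbitrary off-lattice reconstructions of the surface. Note that $\varphi_0$ does not depend on $a$ or $\kappa$. We write $\varphi_\omega(\nu):=\varphi(R^{-1}\nu)$, where $R$ is any representative of $\omega$.

The *adhesion coefficient* is $\tau:=\inf\lambda_\theta(Q)$, where the infimum runs over flat sequences of films with $\nu=-e_3$ and $\Lambda_n=\Lambda$. With $W$ as in (1.1), put
$$W_\theta:=(W+\tau e_3)\cap\{z_3>0\},\qquad w:=3|W|^{1/3},\qquad w_\theta:=3|W_\theta|^{1/3}.$$
Finally, let $\sigma:=a\rho\int K_\kappa(h)(h_3)_+\,dh$. This is a positive constant times $a/\kappa$.

### 2.5. Main results

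There is an absolute constant $\varepsilon_0>0$ with the following property. For all $\varepsilon\in(0,\varepsilon_0]$, $K$ and $\theta$ as above, there is $a_0$ such that the three theorems below hold whenever
$$a\ge a_0,\qquad 0<a\kappa\le1/a_0.\tag{2.2}$$

**Theorem 2.1** (Local crystallization). *Every finite packing satisfies $F(X)\ge c\,\#\partial X$, and every film satisfies $F_\theta(X)\ge c\,\#\partial X$.*

We call $N$-particle configurations $X_N$ *almost minimizers* if their energy exceeds the infimum by $o(N^{2/3})$. This includes ground states.

**Theorem 2.2** (Single crystal and Wulff shape). *The function $\varphi$ is Lipschitz, $\sigma\le\varphi\le\sigma+C$, and the following statements hold.*

1. *As $N\to\infty$,*
$$\inf_{\#X=N}\mathcal V(X)=e_\Lambda N+w\,(N/\rho)^{2/3}+o(N^{2/3}).$$
2. *For every sequence $X_N$ of almost minimizers of $\mathcal V$ there are rigid motions $T_N$ such that*
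$$\#\big(T_NX_N\,\triangle\,(\Lambda\cap r_NW)\big)=o(N),\qquad\text{where }\rho|r_NW|=N.$$

**Theorem 2.3** (Epitaxy and Winterbottom shape). *We have $|\tau-(1-2\theta)\sigma|\le C$, and the following statements hold.*

1. *As $N\to\infty$, the infimum over films satisfies*
$$\inf_{\#X=N}\mathcal V_\theta(X)=e_\Lambda N+w_\theta\,(N/\rho)^{2/3}+o(N^{2/3}).$$
2. *For every sequence $X_N$ of almost minimizers of $\mathcal V_\theta$ there are $b_N\in\mathcal L$ such that*
$$\#\big((X_N-b_N)\,\triangle\,(\Lambda\cap r_NW_\theta)\big)=o(N),\qquad\text{where }\rho|r_NW_\theta|=N.$$

The dewetting condition $\theta<1$ is sharp. For $\theta\ge1$, a disc of $N$ sites in the first layer of $\Lambda\setminus S$ has $F_\theta\le C_*N^{1/2}$, so there is no positive term of order $N^{2/3}$.

From now on we assume (2.2), and we increase $a_0$ finitely many times.

## 3. Local crystallization

For site functions $\alpha,\alpha'$ we write $\alpha\preceq\alpha'$ if there is a constant $M$ such that
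$$\sum_{x\in X}\zeta(x)\big(\alpha(x)-\alpha'(x)\big)\le M\operatorname{Lip}(\zeta)\,\#\partial X$$
for all finite packings $X$ and all Lipschitz $\zeta:\mathbb R^3\to[0,1]$. This implies $\sum\alpha\le\sum\alpha'$, and also $[\alpha]\le[\alpha']$ along admissible sequences. The relation is unaffected by moving a total mass $O(\#\partial X)$ over a bounded mean distance.

For $0<t\le1$ define
$$\Gamma_t(x):=1_{\partial X}(x)+\sum_{b\in\partial X}\frac{t}{(1+|x-b|)^2(1+t|x-b|)^3}.$$

**Lemma 3.1.** *With an absolute constant $C$, we have $\Gamma_t\preceq C1_{\partial X}$, and every regular $x$ satisfies*
$$\sum_{y\in X\cup\Lambda_x,\ [x,y]\cap Z\ne\emptyset}(1+t|x-y|)^{-6}\le Ct^{-4}\,\Gamma_t(x).$$
*Consequently $|s|\le C\Gamma_1$ and $|k|\le C_*\Gamma_1$.*

*Proof.* For fixed $b$, the kernel in $\Gamma_t$ has sum at most $C$ over $x\in X$, and first moment at most $C/t$. This gives the first claim.

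For the second, fix a defect $b$, put $r:=|x-b|$, and consider the points $y$ with $\operatorname{dist}(b,[x,y])\le2$. If $r\le10$, they contribute at most $Ct^{-3}$. If $r>10$, the balls $B(y,1/2)$ lie outside $B(x,r/2)$, inside a cone with vertex $x$ and aperture $C/r$, and they cover each point at most twice. The contribution is then at most
$$Cr^{-2}\int_{r/2}^\infty \varrho^2(1+t\varrho)^{-6}\,d\varrho\le Ct^{-3}r^{-2}(1+tr)^{-3}.$$
Now sum over $b$. The last claim follows from (2.1), because $s$ and $k$ are bounded and vanish for the packing $\Lambda_x$. ∎

The short-range energy selects the hexagonal close packing.

**Proposition 3.2.** *If $\varepsilon_0$ is small enough, then $s\succeq c1_{\partial X}$.*

*Proof.* Let $X^-:=\{x:\deg x<12\}$. Define $u^R$ like $u$, keeping only distances at most $R$. Lemma 3.1 with $t=1/R$ gives
$$|u-u^R|\le CR^{-2}\Gamma_{1/R}\preceq CR^{-2}1_{\partial X}$$
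with absolute constants. It therefore suffices to find an absolute $c_1>0$ such that, for all large $R$,
$$u^R\succeq c_11_{\partial X}-C(R)1_{X^-}.\tag{3.1}$$
Indeed, we then fix $R$ with $CR^{-2}\le c_1/2$ and take $\varepsilon_0\le1/C(R)$.

Call $x$ *deep* if it is so far from $X^-$ that Lemma A.3 applies with radius $2R$. For each deep $x$, choose a Barlow packing that agrees with $X$ on $B(x,2R)$, and number its layers so that $x$ is in layer $0$. With $J_q^R$ and $J_2$ as in Lemma A.4, we have $u^R(x)=u_+(x)+u_-(x)$, where
$$u_\pm(x)=\sum_{q\ge2}J_q^R\big(1_{\{q\text{ even}\}}-1_{\{\text{layers }0\text{ and }\pm q\text{ are aligned}\}}\big).$$
Fix a sign, and let $j\ge1$ be the first index for which layer $\pm j$ is cubic. The terms with $q\le j$ vanish.

If $j=1$, then $u_\pm(x)\ge J_2/2$ by Lemma A.4. In this case we call $x$ *marked*. A deep particle with the hcp pattern is always marked if one of its neighbors has the fcc pattern.

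If $j\ge2$, then $u_\pm(x)\ge-\sum_{q>j}|J_q^R|$, and this sum vanishes unless $jh_0\le R$. We move this negative amount to a particle $x'$ of layer $\pm(j-1)$ nearest to $x$. The particle $x'$ is marked or not deep. It has the hcp pattern, which determines the direction of the layers. So for given $x'$ and $j$ there are at most three possible $x$ on each side, and the total moved to $x'$ is at most
$$6\sum_{q\ge3}(q-2)|J_q^R|\le J_2/4.$$
Particles that are not deep lie within a bounded distance of $X^-$. Hence $u^R\succeq\frac14J_21_{\rm marked}-C(R)1_{X^-}$.

Finally, let $b$ be a defect such that all particles in $B(b,r_0+4)$ are deep. Some particle $y\in B(b,r_0+2)$ has the fcc pattern, since otherwise $b$ would be regular. Either $y$ is marked, or its adjacent layers are hexagonal and a neighbor of $y$ is marked. Thus $1_{\partial X}\preceq C1_{\rm marked}+C(R)1_{X^-}$ with $C$ absolute, and (3.1) follows. ∎

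The Kac term is handled by the following form of the Kepler inequality.

**Proposition 3.3.** *There is a probability density $\chi(z)=c\,e^{-|z|/r_1}$, with $r_1$ absolute, such that every saturated packing $Y$ carries functions $(\psi_y)_{y\in Y}$ with the following properties.*

1. *$\sum_y\psi_y=1$, and $c\chi(\cdot-y)\le\psi_y\le C\chi(\cdot-y)$.*
2. *$\int\psi_y\ge1/\rho$. If $y$ is $\eta$-bad, then $\int\psi_y\ge1/\rho+c(\eta)$.*
3. *$\psi_y$ depends only on $Y\cap B(y,r_*)$, and the construction commutes with isometries.*
4. *If $y$ is regular, then $\psi_y$ has integral $1/\rho$ and barycenter $y$.*

*Proof.* Let $\mathcal C_y\subset B(y,1)$ be the Voronoi cell of $y$. Take the regions $P$ and the shares $t(P,y)$ of Theorem A.1, and let $z_P$ be the center of the smallest ball containing $P$. Define signed measures
$$\varpi_y:=1_{\mathcal C_y}\,dz+\sum_P\big(t(P,y)-|P\cap\mathcal C_y|\big)\,\delta_{z_P}.$$
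They add up to Lebesgue measure. Each $\varpi_y$ has mass $\sum_Pt(P,y)$, has total variation at most $C$, and is supported in $\overline B(y,r_*)$. Apply this construction to $RY$, pull the result back by $R$, and average over $R\in O(3)$. The averaged measures, still denoted $\varpi_y$, keep these bounds and the lower bounds on the mass from Theorem A.1. They also commute with all isometries.

Set $\psi_y:=\chi*\varpi_y$. For $|y'-y|\le r_*$ we have $|\chi(z-y')/\chi(z-y)-1|\le e^{r_*/r_1}-1$. Since $\varpi_y$ has mass at least $1/\rho$, property 1 holds when $r_1$ is large. Properties 2 and 3 are inherited from $\varpi_y$. By property 3, it suffices to check property 4 for $Y=\Lambda$. There all the integrals are equal, hence equal to $1/\rho$, and the barycenter is fixed by the stabilizer of $y$. ∎

Given a finite packing $X$, extend it to a saturated packing $Y$. This adds no point within distance $r_0-1$ of a regular particle. For $x\in X$ put
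$$p_x:=\frac{\psi_x}{\int\psi_x},\qquad m:=\frac1\rho\sum_{x\in X}p_x,\qquad\tilde k(x):=\int p_x\,(1-K_\kappa*m).$$
Properties 1 and 2 give $0\le m\le1$, and so $\tilde k\ge0$. Moreover,
$$\min\{m,1-m\}\ge c(\eta)\quad\text{on }B(x,1)\text{ whenever }x\text{ is }\eta\text{-bad in }X.\tag{3.2}$$
Indeed, $m\ge p_x/\rho$. If $x$ is also bad in $Y$, then $1-m\ge\psi_x-p_x/\rho\ge c(\eta)\psi_x$. Otherwise there is $y\in Y\setminus X$ with $|y-x|<2$, and $1-m\ge\psi_y$.

**Proposition 3.4.** *We have $|k-\tilde k|\le C\kappa\,\Gamma_\kappa\preceq C\kappa1_{\partial X}$.*

*Proof.* Let $\mathfrak d_X(x,y):=K_\kappa(x-y)-\iint K_\kappa(z-z')p_x(z)p_y(z')\,dz\,dz'$. For $i=1,2$ we have
$$|D^iK_\kappa(z+z')|\le C\kappa^{3+i}(1+\kappa|z|)^{-6}(1+|z'|)^6.$$
The $p_x$ decay exponentially, so Taylor's formula gives
$$|\mathfrak d_X(x,y)|\le C\kappa^4(1+\kappa|x-y|)^{-6}.$$
If $x$ and $y$ are both regular, the first-order term vanishes by property 4, and $\kappa^4$ improves to $\kappa^5$.

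For the packing $\Lambda$ we have $m=1$ and $k=\tilde k=0$. Therefore
$$\rho\big(k(x)-\tilde k(x)\big)=\sum_{y\in\Lambda}\mathfrak d_\Lambda(0,y)-\sum_{y\in X}\mathfrak d_X(x,y).$$
Both sums are $O(\kappa)$, which settles the case of a defect $x$.

If $x$ is regular, write the first sum over $\Lambda_x$. By (2.1) and property 3, the terms with $[x,y]\cap Z=\emptyset$ cancel. The terms of the second sum in which $y$ is a defect add up to at most
$$C\kappa^4\sum_{b\in\partial X}(1+\kappa|x-b|)^{-6}\le C\kappa\Gamma_\kappa(x).$$
By Lemma 3.1, all the remaining terms add up to at most $C\kappa^5\kappa^{-4}\Gamma_\kappa(x)$. ∎

The same density $m$ controls the attraction of the substrate.

**Lemma 3.5.** *There is a function $\Psi$ with $0\le\Psi(z)\le C_*(1+|z_3|)^{-3}$ such that, for every film, $-U(x)\le\int p_x\Psi$ and*
$$\int\zeta m\Psi\le a\,\mathcal R(\zeta)$$
*for all Lipschitz $\zeta:\mathbb R^3\to[0,1]$, where*
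$$\mathcal R(\zeta):=\int\zeta m(1-K_\kappa*m)+\iint K_\kappa(h)\,m(z)\,|\zeta(z-h)-\zeta(z)|\,dz\,dh.$$

*Proof.* Let $f:=\zeta m$, $h_3\neq0$ and $t\in\mathbb R$. Telescoping along $z,z+h,z+2h,\dots$ gives
$$\int_{\{t<z_3<t+|h_3|\}}f\le\int\big(f(z)-f(z+h)\big)_+\,dz .$$
Use $(m(z)-m(z+h))_+\le m(z)(1-m(z+h))$ and integrate against $K_\kappa(h)$. With $\Phi(t):=\int_{\{h_3>t\}}K_\kappa$, we obtain
$$2\int_{\{z_3>t\}}\zeta m\,\Phi(z_3-t)\le\mathcal R(\zeta).\tag{3.3}$$
The function $\Phi$ is $C\kappa$-Lipschitz and $\Phi(0)=1/2$, so $\Phi\ge1/4$ on $[0,c/\kappa]$. A weighted sum of (3.3) over $t\in(c/\kappa)\mathbb Z$ then gives $\int\zeta m(1+\kappa|z_3|)^{-3}\le C\mathcal R(\zeta)$.

The sum $\rho^{-1}\sum_{y\in S}K_\kappa(x-y)$ equals $\Phi(x_3)+O(\kappa)$, and it vanishes for $x_3>1/\kappa$. The short-range part of $-U(x)$ is at most $C(1+x_3)^{-3}$. Since $p_x$ decays exponentially, $-U(x)\le\int p_x\Psi$ holds with
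$$\Psi(z):=2a\theta\,\Phi(z_3+\kappa^{-1/2})1_{\{z_3>-\kappa^{-1/2}\}}+C(1+a\sqrt\kappa)(1+\kappa|z_3|)^{-3}.$$
Thus $\int\zeta m\Psi\le(a\theta+C+Ca\sqrt\kappa)\mathcal R(\zeta)$. Because $\theta<1$, this is at most $a\mathcal R(\zeta)$ when $a_0$ is large. ∎

*Proof of Theorem 2.1.* Propositions 3.2 and 3.4 give $F(X)\ge(c-Ca\kappa)\#\partial X+a\sum\tilde k$. For a film, Lemma 3.5 with $\zeta=1$ gives $a\sum\tilde k+\sum U\ge0$. ∎

## 4. Compactness

Admissible sequences converge to polycrystals.

**Proposition 4.1.** *Let $(X_n,\ell_n)$ be admissible. Along a subsequence, the grains can be numbered $G_n^0,G_n^1,\dots$, some possibly empty and $G_n^0$ having lattice $\Lambda$, so that the following statements hold.*

1. *$G_n^i/\ell_n\to E_i$ in $L^1_{\rm loc}$, and the orientation of $G_n^i$ converges to some $\omega_i$.*
2. *$(E_i)$ is a Caccioppoli partition of a set $E$ of finite volume and perimeter, and $\rho^{-1}\ell_n^{-3}\sum_{x\in X_n}\delta_{x/\ell_n}\to1_E\,dz$ vaguely.*
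3. *$\beta\ge c\,\mathcal H^2\llcorner\bigcup_i\partial^*E_i$.*

*If $\#X_n=\rho\ell_n^3$, the packings can be translated so that $|E|>0$. Moreover, every finite packing satisfies $\#\partial X\ge c(\#X)^{2/3}$.*

*Proof.* The boundaries of the grains are essentially disjoint subsets of $\partial Z$. So their total area in an open set is at most $16\pi$ times the number of defects within distance $2$ of that set. The compactness theorem for Caccioppoli partitions [2, Theorem 4.19 and Remark 4.20] gives the convergence of the grains and of their union. Lower semicontinuity of the perimeter gives statement 3.

A Voronoi cell of the lattice of a grain that meets this grain is centered at a particle. Either the cell lies inside the grain, or its center is within distance $3$ of a defect. Also, only $O(\#\partial X)$ particles lie outside the grains. Hence the grains are, up to volume $O(\#\partial X)$, the union of cells of volume $1/\rho$ around all but $O(\#\partial X)$ particles. This gives statement 2.

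Together with the isoperimetric inequality, it also gives $\#X\le C(\#\partial X)^{3/2}$. If $\#X_n=\rho\ell_n^3$, the rescaled union of the grains has volume tending to $1$ and bounded perimeter. By the relative isoperimetric inequality in the cubes of a unit grid, its volume in some cube is bounded away from zero. We translate that cube to the origin. ∎

Up to $\mathcal H^2$-null sets, $\bigcup_i\partial^*E_i$ is the disjoint union of the *free surfaces* $\partial^*E_i\cap\partial^*E$ and the *interfaces* $\Sigma_{ij}:=\partial^*E_i\cap\partial^*E_j$, $i<j$; see [2, Theorem 4.17].

Set $\mu:=[\tilde k]\ge0$. By Section 3,
$$c\beta\le[s]\le C\beta,\qquad\big|[k]-\mu\big|\le C\kappa\beta,\qquad[\,|s|+a|k|\,]\le C_*\beta.\tag{4.1}$$
For $a_0$ large it follows that
$$\lambda\ge c\beta+a\mu.\tag{4.2}$$

Let $m_n$ be the density $m$ associated with $X_n$. The functions $m_n(\ell_n\cdot)$ take values in $[0,1]$ and converge weakly to $1_E$, so they converge in $L^1_{\rm loc}$. The mass of $p_x$ outside $B(x,\sqrt{\ell_n})$ is $O(e^{-c\sqrt{\ell_n}})$. Hence, for $\zeta\in C_c^\infty(\mathbb R^3)$,
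$$\int\zeta\,d\mu=\lim_{n\to\infty}\rho\,\ell_n^{-2}\int\zeta(z/\ell_n)\,m_n(1-K_\kappa*m_n)\,dz.\tag{4.3}$$

## 5. Lower bound

Throughout this section we consider an admissible sequence and its limit from Proposition 4.1. We write $\nu$ for the outer normal of $E$.

**Lemma 5.1.** *We have $a\mu\ge\sigma\mathcal H^2\llcorner\partial^*E$.*

*Proof.* Let $0\le\xi\le\zeta$ be test functions. For fixed $h$,
$$\ell_n^{-2}\int\zeta(z/\ell_n)\,m_n(z)(1-m_n(z+h))\,dz\ge\ell_n^{-2}\int\xi(z/\ell_n)\big(m_n(z)-m_n(z+h)\big)\,dz.$$
The right side tends to $\int_Eh\cdot\nabla\xi=\int_{\partial^*E}\xi\,h\cdot\nu$, whose supremum over $\xi$ is $\int_{\partial^*E}\zeta\,(h\cdot\nu)_+$. Integrate against $K_\kappa(h)$, and use Fatou's lemma and (4.3). ∎

The next estimate is the reason why grain boundaries are expensive.

**Proposition 5.2.** *For every $\delta>0$ there is $C(\delta)$, independent of $a$ and $\kappa$, such that*
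$$d(\omega_i,\omega_j)\,\mathcal H^2\le\delta\beta+C(\delta)\mu\quad\text{on }\Sigma_{ij}.$$

*Proof.* **Step 1.** We show that $[1_{\eta\text{-bad}}]\le C(\eta)\mu$. The function
$$g:=m(1-K_\kappa*m)+(1-m)K_\kappa*m$$
is a convex combination of $m$ and $1-m$. By (3.2), $g\ge c(\eta)$ on the unit ball around each bad particle. Moreover $g=2m(1-K_\kappa*m)+(K_\kappa*m-m)$. Since $K$ is even, the last term has integral $O(\ell_n)$ against $\zeta(\cdot/\ell_n)$ for smooth $\zeta$. The claim follows from (4.3).

**Step 2.** There are $\eta>0$ and $R\ge2$, depending only on $\delta$, with the following property. If $x,y$ are regular, $|x-y|\le2/\delta+2$, and $B(x,R-1)$ contains no $\eta$-bad particle, then the orientations of $\Lambda_x$ and $\Lambda_y$ are at distance at most $\delta$.

Otherwise, take counterexamples with $x=0$, $\eta\to0$ and $R\to\infty$, and pass to a local limit. In the limit every particle has twelve neighbors, so the limit is a Barlow packing by Theorem A.2. It contains two hcp patches of different orientations. But the hcp pattern contains only one planar regular hexagon around its center, and this hexagon must lie in a layer. All layers are translates of each other, so the two orientations agree. This is a contradiction.

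**Step 3.** Let $Z'$ be the closed $3$-neighborhood of the defects, and let $Z''$ be the closed $(R+1)$-neighborhood of the $\eta$-bad particles. Suppose that $z,z'$ lie in grains with orientations $\omega,\omega'$, and that $|z-z'|\ge1$. We claim that
$$d(\omega,\omega')\le\delta\,\mathcal H^1([z,z']\cap Z')+2\,\mathcal H^1([z,z']\cap Z'').\tag{5.1}$$
As $d\le2$, we may assume that the first length is at most $2/\delta$ and that no bad particle is within distance $R$ of the segment.

The segment then stays at distance less than $1$ from $X$. Indeed, every direction makes an angle of at most $45^\circ$ with a vector of either pattern. So a point at distance exactly $1$ from a good particle is within distance $2\sin22.5^\circ+\eta<1$ of another particle.

Consequently every point of $[z,z']\setminus Z$ lies in a grain. The lattice can change only across those components of $[z,z']\cap Z'$ that meet $Z$. Each of them has length between $1$ and $2/\delta$, and its endpoints are outside $Z$. By Step 2, each changes the orientation by at most $\delta$. This proves (5.1).

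**Step 4.** Let $z_0\in\Sigma_{ij}$, and let $\nu_0$ be the normal at $z_0$ pointing into $E_j$. Put $B:=B(z_0-r\nu_0,r)$. Integrate (5.1) over the points $z\in\ell_nB\cap G_n^i$ for which $z':=z+2r\ell_n\nu_0$ lies in $G_n^j$. By Fubini's theorem, we obtain in the limit
$$d(\omega_i,\omega_j)\,|B\cap E_i\cap(E_j-2r\nu_0)|\le Cr\big(\delta\beta+R^3[1_{\eta\text{-bad}}]\big)\big(\overline B(z_0,2r)\big).$$
The volume on the left is $(1+o(1))|B|$ as $r\to0$. Differentiate with respect to $\mathcal H^2\llcorner\Sigma_{ij}$, use Step 1, and rename $\delta$. ∎

It remains to treat the free surfaces and the substrate. Let $s_S$ and $k_S$ be the sums of $s$ and $k$ over the packing $S$, per unit area of $\Pi$. Put
$$\tau_1:=(1-\theta)\sigma-s_S-a\theta k_S.$$

**Proposition 5.3.** *We have $\lambda\ge\varphi_{\omega_i}(\nu)\mathcal H^2$ on $\partial^*E_i\cap\partial^*E$. For films, the following also hold.*

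1. *$\lambda_\theta\ge\tau\mathcal H^2$ on $\Pi\cap\partial^*E_0$.*
2. *$\lambda_\theta\ge0$ on $\Pi\setminus\partial^*E$.*
3. *$\lambda_\theta\ge(\tau_1-Ca\kappa)\mathcal H^2+c\beta'+a\theta\mu'$ on $\Pi\cap\partial^*E\cap B(0,M)$. Here $M>0$ is arbitrary, and primes refer to the admissible sequence $X_n':=X_n\cup(S\cap B(0,2M\ell_n))$.*

*Proof.* At $\mathcal H^2$-almost every $z\in\partial^*E_i\cap\partial^*E$, the sets $E_i$ and $E$ blow up to the same half-space. The measures $\beta$ and $\lambda$ blow up to their densities at $z$ times $\mathcal H^2\llcorner\nu^\perp$.

Let $R_n\to R$ represent the orientations of $G_n^i$, and let $r_n\to0$ sufficiently slowly. By a diagonal argument, the packings
$$R_n^{-1}(X_n-\ell_nz)\cap B(0,10r_n\ell_n),$$
with the scales $r_n\ell_n$, form a flat sequence with normal $R^{-1}\nu$. Its energy in $Q$ is the density of $\lambda$ at $z$, because the truncation changes the sum of the site energies in $r_n\ell_nQ$ by only $O(1)$. The first claim follows from the definition of $\varphi$. Statement 1 is proved in the same way, with $R_n$ the identity and $\ell_nz$ replaced by a nearest point of $\mathcal L$.

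For statement 2, Lemma 3.5 together with (4.2) and (4.3) gives
$$\int\zeta\,d\lambda_\theta\ge-C_*\int_E|\nabla\zeta|$$
for test functions $0\le\zeta\le1$. The set $E$ has density zero at $\mathcal H^2$-almost every point of $\Pi\setminus\partial^*E$. For a cutoff at scale $r$ around such a point, the right side is $o(r^2)$. The negative part of $\lambda_\theta$ is absolutely continuous with respect to $\mathcal H^2\llcorner\Pi$, so statement 2 follows.

For statement 3, let $U^s$ and $a\theta U^k$ be the short-range and Kac parts of $U$. In $X_n'$, each film–substrate interaction is shared equally by its two particles. Assigning it entirely to the film particle does not change the limit measures. Thus, in $B(0,M)$,
$$[s]'=[s]+[U^s]+s_S\mathcal H^2\llcorner\Pi,\qquad[k]'=[k]+[U^k]+k_S\mathcal H^2\llcorner\Pi,$$
and so
$$\lambda_\theta=[s]'+a\theta[k]'+a(1-\theta)[k]-(s_S+a\theta k_S)\mathcal H^2\llcorner\Pi.\tag{5.2}$$
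A defect of $X_n$ is either a defect of $X_n'$ or within distance $r_0$ of $\Pi$. Hence $\beta\le\beta'+C\mathcal H^2\llcorner\Pi$. Now apply (4.1) to both sequences and Lemma 5.1 to $X_n$. ∎

## 6. Upper bound

We cover the faces of a polytope with nearly optimal surface patches. In the next lemma, $(e,\varphi_e,C_e)$ stands for either $(s,\varphi_0,C)$ or $(s+ak,\varphi,C_*)$.

**Lemma 6.1.** *For each $\nu\in\mathbb S^2$ and $\delta>0$ there is $T\ge1$ with the following property. Let $P$ be an open convex polytope with a face $\Sigma$ whose outer normal $\nu'$ satisfies $|\nu-\nu'|\le1/10$. Then the packings $\Lambda\cap\ell P$ can be modified within distance $2T$ of $\ell\Sigma$ so that, as $\ell\to\infty$,*
$$[e]\le\big(\varphi_e(\nu)+C_e|\nu-\nu'|+\delta\big)\mathcal H^2\quad\text{on }\Sigma.$$
*For $e=s$, the number $T$ and the modification do not depend on $a$ or $\kappa$. If $P\subset\{z_3>0\}$ and $\Sigma\subset\Pi$, there is likewise a modification into films with $\lambda_\theta\le(\tau+\delta)\mathcal H^2$ on $\Sigma$. Several faces can be modified at once, and $\beta\le CT\mathcal H^2\llcorner\partial P$, where $T$ is the largest value used.*

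*Proof.* **Step 1 (The patch).** Take a flat sequence with $[e](Q)\le\varphi_e(\nu)+\delta/2$, and fix a small $t>0$. For large $n$, put $T:=\ell_n$ and $Y^0:=\Lambda_n\cap\{z\cdot\nu<0\}$. The set $\mathcal D:=(X_n\triangle Y^0)\cap TQ$ has $o(T^3)$ points. By averaging, there is a cube $Q'=T'Q$ with $(1-2t)T<T'<(1-t)T$ such that
$$\sum_{y\in\mathcal D}\big(1+\operatorname{dist}(y,\partial Q')\big)^{-3}=o(T^2).\tag{6.1}$$
The *patch* is $X_n\cap Q'$, with the points of $\mathcal D$ within distance $1$ of $\partial Q'$ removed. By flatness and (4.1),
$$\sum_{x\in X_n\cap Q'}e(x)\le\big(\varphi_e(\nu)+\delta/2+O(t)+o(1)\big)T^2.\tag{6.2}$$

**Step 2 (Tiling).** Take a square grid of mesh $T+4$ in $\nu^\perp$, parallel to the sides of $Q$. Project it along $\nu$ onto the plane of $\ell\Sigma$. Move each grid point by at most $2$ to a point $b$ with $\Lambda_n+b=\Lambda$. Keep the points that lie over $\ell\Sigma$ and are at distance at least $10T$ from the other faces. The cubes $TQ+b$ are disjoint.

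In each $Q'+b$, replace $Y:=\Lambda\cap\ell P$ by the translated patch. The result $Y'$ is a packing, because all its particles within distance $1$ of $\partial Q'+b$ belong to $\Lambda$. Its defects lie within distance $CT$ of $\partial(\ell P)$, which gives the bound on $\beta$. In particular the edges of $P$ carry no energy in the limit.

**Step 3 (Energy).** Adding or removing a particle at distance $r$ from $\partial Q'+b$ changes the sum of the site energies on the other side of this surface by at most $C_e(1+r)^{-3}$.

In $TQ+b$, the packings $Y$ and $Y^0+b$ differ only in a slab of thickness $C(1+T|\nu-\nu'|)$. The particles outside $TQ+b$ have total interaction $O(t^{-3})$ with those in $Q'+b$. By (6.1), the energy of $Y'$ in $Q'+b$ therefore differs from the sum in (6.2) by at most
$$C_e|\nu-\nu'|T^2+o(T^2).$$

Outside the cubes $Q'+b$, the energy of $Y'$ differs from that of $Y$ by at most the same amount per cube. The site energies of $Y$ are bounded by $C_e(1+\operatorname{dist}(x,\partial(\ell P)))^{-3}$. So they contribute $O(t)+o(1)$ per unit area outside the cubes. There are at most $T^{-2}$ cubes per unit area. We conclude by choosing first $t$ small and then $n$ large.

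For a face in $\Pi$, use a flat sequence of films and vectors $b\in\mathcal L$. The same estimates apply, because $U$ is $\mathcal L$-periodic and $|U(x)|\le C_*(1+x_3)^{-3}$. ∎

We deduce that the Kac term contributes an almost isotropic surface tension.

**Proposition 6.2.** *The function $\varphi$ is Lipschitz. The function $\varphi_0$ satisfies $0\le\varphi_0\le C$ and is $L$-Lipschitz, with $L\geq1$ independent of $a$ and $\kappa$. For every $\delta\in(0,1]$, if $a\kappa$ is small enough, then*
$$\varphi\ge\sigma,\qquad|\varphi-\sigma-\varphi_0|\le\delta/2.$$
*Moreover, $|\tau-\tau_1|\le Ca\kappa$ and $|\tau-(1-2\theta)\sigma|\le C$.*

*Proof.* The bounds on $\varphi_0$ follow from (4.1) and from testing with an unmodified half-crystal. Apply Lemma 6.1 to a large cube with a face of normal $\nu'$ centered at $0$. This produces a flat sequence with normal $\nu'$, so $\varphi_e(\nu')\le\varphi_e(\nu)+C_e|\nu-\nu'|$ for nearby $\nu,\nu'$. The Lipschitz bounds follow.

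By (4.1) and Lemma 5.1, every flat sequence satisfies $\lambda(Q)\ge(1-Ca\kappa)[s](Q)+\sigma$. This gives both lower bounds on $\varphi$.

For the upper bound, apply Lemma 6.1 with $e=s$ to a sufficiently fine finite net of directions. We get a number $T$, independent of $a$ and $\kappa$, and for every $\nu$ a flat sequence with
$$[s](Q)\le\varphi_0(\nu)+\delta/4,\qquad\beta(Q)\le CT.$$
Let $H:=\{z\cdot\nu<0\}$. In $2\ell_nQ$, this sequence agrees with $\Lambda\cap H$ at distances greater than $2T$ from $\partial H$. So in this cube $m_n=1_H+f$ with $|f(z)|\le C\min\{1,e^{-c(|z\cdot\nu|-2T)}\}$. Up to lateral boundary terms of order $\ell_n$, the integrals of $m_n(1-K_\kappa*m_n)$ and $1_H(1-K_\kappa*1_H)$ over $\ell_nQ$ differ by
$$\int_{\ell_nQ}f\,(1-2K_\kappa*1_H)-\int_{\ell_nQ}f\,K_\kappa*f.$$
Here $|1-2K_\kappa*1_H|\le C\kappa|z\cdot\nu|$ and $|K_\kappa*f|\le C\kappa T$. With (4.3) and (4.1) we get
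$$\big|a[k](Q)-\sigma\big|\le Ca\kappa T^2.\tag{6.3}$$
This proves the upper bound on $\varphi$ when $a\kappa$ is small.

For an unmodified half-crystal, (6.3) holds with $T=1$. In particular $|ak_S-\sigma|\le Ca\kappa$. Since $|s_S|\le C$, we have $|\tau_1-(1-2\theta)\sigma|\le C$. Proposition 5.3(3), applied to flat sequences, gives $\tau\ge\tau_1-Ca\kappa$. For the films $(\Lambda\setminus S)\cap B(0,10\ell_n)$, the measures $[s]'$ and $[k]'$ vanish in $Q$. So (5.2) and (6.3) give $\tau\le\tau_1+Ca\kappa$. ∎

Let $\theta':=\min\{\theta,1-\theta\}$. For $a_0$ large, Proposition 6.2 implies
$$\sigma\le\varphi\le2\sigma,\qquad|\tau|\le(1-\theta')\sigma.\tag{6.4}$$
Then $B(0,\sigma)\subset W\subset\overline B(0,2\sigma)$, and hence
$$0<w_\theta\le w-c\sigma,\qquad w\le10\sigma.\tag{6.5}$$

**Proposition 6.3.** *We have $\limsup_N(N/\rho)^{-2/3}\inf_{\#X=N}F(X)\le w$. The same holds for $F_\theta$ and $w_\theta$.*

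*Proof.* Let $P:=\bigcap_i\{z\cdot\nu_i<\varphi(\nu_i)\}$, with finitely many $\nu_i$ chosen so that $|P|$ is close to $|W|$. By the divergence theorem, its faces satisfy $\sum_i\varphi(\nu_i)\mathcal H^2(\Sigma_i)=3|P|$.

Apply Lemma 6.1 to every face, with $\rho|P|\ell^3=N-N^{5/6}$. The resulting packing has $N-N^{5/6}+O(N^{2/3})$ particles. Add the missing ones as a distant round piece of $\Lambda$, at a cost $O(N^{5/9})$. Letting $\delta\to0$, we find that the upper limit is at most $3|P|^{1/3}$. For films, use $(P+\tau e_3)\cap\{z_3>0\}$ in place of $P$. ∎

## 7. Proof of the main theorems

We use Wulff's theorem in the following form [9]. If $W'$ is a convex body with support function $h_{W'}$, and $\Omega$ has finite perimeter and finite positive volume, then
$$\int_{\partial^*\Omega}h_{W'}(\nu)\,d\mathcal H^2\ge3|W'|^{1/3}|\Omega|^{2/3}.$$
Equality holds only if $\Omega$ is homothetic to $W'$.

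Write $b(\Omega):=\mathcal H^2(\partial^*\Omega\cap\Pi)$. We apply Wulff's theorem to rotations of $W$ and to $W\cap\{z_3\ge-\tau\}$; compare [18]. It gives
$$\mathcal E_\omega(\Omega):=\int_{\partial^*\Omega}\varphi_\omega(\nu)\ge w|\Omega|^{2/3},\qquad\mathcal W(\Omega):=\int_{\partial^*\Omega\setminus\Pi}\varphi(\nu)+\tau b(\Omega)\ge w_\theta|\Omega|^{2/3},\tag{7.1}$$
the latter for $\Omega\subset\{z_3>0\}$. In the second case, equality forces $\Omega$ to be a horizontal translate of a dilate of $W_\theta$. Indeed, a copy that does not touch $\Pi$ has energy at least $w|\Omega|^{2/3}$.

The following lemma extends (7.1) to polycrystals.

**Lemma 7.1.** *There is $A\geq1$, depending only on $L$ and $\theta$, with the following property. Assume (6.4), $\sigma\ge A$, and $|\varphi_\omega-\varphi_{\omega'}|\le\delta+Ld(\omega,\omega')$ for some $\delta\in(0,1]$. Let $(E_i)_{i\ge0}$ be a Caccioppoli partition of a set $E$ with $|E|=1$, with orientations $\omega_i$. Put $D_{ii}:=0$, and $D_{ij}:=\delta+Ld(\omega_i,\omega_j)$ for $i\ne j$.*

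1. *Let $I:=\sum_{i<j}D_{ij}\mathcal H^2(\Sigma_{ij})$. If*
$$\mathcal G:=\sum_i\int_{\partial^*E_i\cap\partial^*E}\varphi_{\omega_i}(\nu)+AI\le w,$$
*then $E=E_i$ for one index $i$, and $\mathcal G=\mathcal E_{\omega_i}(E)=w$.*

2. *Let $E\subset\{z_3>0\}$, let $\omega_0$ be the orientation of $\Lambda$, and let $I_\theta:=I+\sum_iD_{0i}\,b(E_i)$. If*
$$\mathcal G_\theta:=\sum_i\int_{(\partial^*E_i\cap\partial^*E)\setminus\Pi}\varphi_{\omega_i}(\nu)+\tau b(E)+AI_\theta\le w_\theta,$$
*then $E=E_0$ and $\mathcal G_\theta=\mathcal W(E)=w_\theta$.*

*Proof.* In this proof, constants depend only on $L$ and $\theta$. For a union $\Omega$ of grains, let $\iota(\Omega):=\mathcal H^2(\partial^*\Omega\setminus\partial^*E)$ be the area of its interface with the rest of $E$.

**Step 1 (A relative isoperimetric inequality).** In case 1, $\operatorname{Per}(E)\le10$ by (6.5). Let $\Delta_l:=\mathcal E_{\omega_l}(E)-w\ge0$ and $\Delta:=\inf_l\Delta_l$.

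Suppose that $v:=|\Omega|\le1/2$. Then $(1-v)^{2/3}\ge1-v\ge1-\frac45v^{2/3}$. So (7.1) gives $\mathcal E_{\omega_l}(E\setminus\Omega)\ge w-\frac45\mathcal E_{\omega_l}(\Omega)$. On the other hand,
$$\mathcal E_{\omega_l}(\Omega)+\mathcal E_{\omega_l}(E\setminus\Omega)\le w+\Delta_l+4\sigma\iota(\Omega).$$
Hence $\sigma\operatorname{Per}(\Omega)\le\mathcal E_{\omega_l}(\Omega)\le5\Delta_l+20\sigma\iota(\Omega)$ for every $l$. Therefore
$$|\Omega|\le\operatorname{Per}(\Omega)\le C\big(\Delta/\sigma+\iota(\Omega)\big)\qquad\text{whenever }|\Omega|\le1/2.\tag{7.2}$$

**Step 2 (Poincaré and trace inequalities).** Let $f$ take the value $f_i$ on $E_i$, where $|f_i-f_j|\le D_{ij}\le1+2L$. Let $\bar f$ be a median of $f$ on $E$. Apply (7.2) to $\{f>t\}$ for $t>\bar f$ and to $\{f<t\}$ for $t<\bar f$. Integrating over the range of $f$, we get
$$\int_E|f-\bar f|\,dz+\int_{\partial^*E}|f-\bar f|\,d\mathcal H^2\le C(\Delta/\sigma+I).\tag{7.3}$$

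We use (7.3) for two families of functions. The first consists of the coordinates of $\omega_i$ under a fixed smooth embedding of $\mathcal O$ into a Euclidean space. Such an embedding is bi-Lipschitz, and we scale it to be $1$-Lipschitz. The second is $f_i=\delta\xi_i$, where the $\xi_i\in\{0,1\}$ are independent fair coin tosses, so that $|f_i-f_j|$ has mean $\delta/2$ for $i\neq j$. Summing over the coordinates and averaging over the tosses, we obtain
$$\sum_{i,j}D_{ij}|E_i||E_j|\le C(\Delta/\sigma+I).$$
So for some index $l$, the function $f_i:=D_{li}\geq 0$ has mean at most $C(\Delta/\sigma+I)$. Its median is at most twice its mean. Using (7.3) once more, we get
$$\int_{\partial^*E}f\,d\mathcal H^2\le C_1(\Delta/\sigma+I).$$

**Step 3 (Case 1).** Since $\varphi_{\omega_i}\ge\varphi_{\omega_l}-D_{li}$, we have
$$0\ge\mathcal G-w\ge\Delta_l-C_1(\Delta/\sigma+I)+AI.$$
If $A\ge2C_1$, this forces $\Delta_l=I=0$. By (7.2), every union of grains of volume at most $1/2$ is then null. So one grain fills $E$, and (7.1) gives $\mathcal G=w$.

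**Step 4 (Case 2).** By the divergence theorem, $b(\Omega)\le\mathcal H^2(\partial^*\Omega\setminus\Pi)$. So (6.4) gives $\mathcal W(\Omega)\ge\frac12\theta'\sigma\operatorname{Per}(\Omega)$. The same estimate for $\mathcal G_\theta$ gives $\operatorname{Per}(E)\le C$. Step 1, with $\mathcal W$ in place of $\mathcal E_{\omega_l}$, now yields (7.2) with $\Delta:=\mathcal W(E)-w_\theta$.

Next, $\mathcal W(E)\ge\mathcal E_{\omega_0}(E)-3\sigma b(E)\ge w-3\sigma b(E)$. By (6.5),
$$\Delta/\sigma+3b(E)\ge c.\tag{7.4}$$
We claim that every union of grains satisfies
$$\mathcal H^2(\partial^*\Omega\cap\partial^*E)\le C\big(\Delta/\sigma+\iota(\Omega)+b(\Omega)\big).$$
For $|\Omega|\le1/2$ this follows from (7.2). Otherwise, insert $b(E)\le b(\Omega)+\operatorname{Per}(E\setminus\Omega)$ into (7.4) and apply (7.2) to $E\setminus\Omega$. This shows that the bracket is at least $c$, while the left side is at most $\operatorname{Per}(E)\le C$.

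Integrating the claim over the superlevel sets of $f_i:=D_{0i}$ gives $\int_{\partial^*E}f\le C_2(\Delta/\sigma+I_\theta)$. As in Step 3, $A\ge2C_2$ forces $\Delta=I_\theta=0$, and one grain fills $E$. By (7.4) this grain has positive contact area. Since $I_\theta=0$, it is $E_0$. ∎

*Proof of Theorems 2.2 and 2.3.* The statements about $\varphi$ and $\tau$ are contained in Proposition 6.2.

**Step 1 (Choice of the constants).** Let $c_0\le1$ be a constant that can serve as $c$ in Proposition 4.1(3), in (4.2) and in Proposition 5.3(3). Take $A$ from Lemma 7.1, and set
$$\delta:=\frac{c_0^2}{2(A+1)},\qquad\delta':=\frac{c_0}{2AL}.$$
None of these numbers depends on $a$ or $\kappa$. We now fix $a_0$ so large that:

- $\sigma\ge A$, and Proposition 6.2 holds with this $\delta$;
- the errors $Ca\kappa$ in Propositions 5.3(3) and 6.2 add up to at most $\delta$;
- $a\theta\ge AL\,C(\delta')$, with $C(\delta')$ from Proposition 5.2.

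The hypotheses of Lemma 7.1 on $\varphi$ and $\tau$ then hold. By Propositions 4.1(3) and 5.2, every admissible sequence satisfies
$$c_0\beta+a\theta\mu\ge\frac{c_0}2\beta+AL\big(\delta'\beta+C(\delta')\mu\big)\ge(AD_{ij}+\delta)\mathcal H^2\quad\text{on }\Sigma_{ij}.\tag{7.5}$$
By (4.2), (7.5) and Proposition 5.3, $\lambda$ dominates the surface measure whose total mass is $\mathcal G$.

Now consider films. For $i\ne0$, the set $\partial^*E_i\cap\Pi\cap B(0,M)$ is part of an interface for the sequence $X_n'$, between two distinct grains with limit orientations $\omega_i$ and $\omega_0$. Apply (7.5) to $X_n'$, and use Proposition 5.3(3) and $|\tau-\tau_1|\le Ca\kappa$. As $M$ is arbitrary, this gives
$$\lambda_\theta\ge(\tau+AD_{0i})\mathcal H^2\quad\text{on }\partial^*E_i\cap\Pi.$$
With Proposition 5.3(1) and (2), we see that $\lambda_\theta$ dominates the surface measure whose total mass is $\mathcal G_\theta$.

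**Step 2 (Conservation of mass).** Let $(\bar F,\bar w)$ stand for $(F,w)$ or $(F_\theta,w_\theta)$, and set
$$\gamma:=\liminf_{N\to\infty}(N/\rho)^{-2/3}\inf_{\#X=N}\bar F(X).$$
By Theorem 2.1 and Propositions 4.1 and 6.3, $0<\gamma\le\bar w$.

Take any sequence with $\#X_n=\rho\ell_n^3\to\infty$ and $\ell_n^{-2}\bar F(X_n)\to\gamma$. It is admissible by Theorem 2.1. By Proposition 4.1 there are $b_n$ such that $X_n-b_n$ has a limit $E$ with $\alpha:=|E|\in(0,1]$. For films, we may assume that either $b_n\in\mathcal L$ for all $n$, or $(b_n)_3/\ell_n\to\infty$.

Split $X_n$ by the sphere $\partial B(b_n,t\ell_n)$, with $t$ uniformly distributed in $(r,2r)$. Two particles $x,y$ are separated with probability at most $|x-y|/(r\ell_n)$. So the mean interaction between the two parts is at most $C_*\ell_n^2/r$ in absolute value. Each part is itself a competitor with its own number of particles, and has $\bar F\ge0$. Letting $n\to\infty$ and then $r\to\infty$, we obtain
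$$\gamma\ge\gamma\big(\alpha^{2/3}+(1-\alpha)^{2/3}\big).$$
Hence $\alpha=1$. Discarding the outer part also gives
$$\int\zeta_r\,d\bar\lambda\le\gamma+C_*/r,\qquad\zeta_r(z):=\min\{1,(2-|z|/r)_+\}.\tag{7.6}$$
Here $\bar\lambda$ is the limit energy measure of the translated sequence. It is $\lambda_\theta$ for films with $b_n\in\mathcal L$. It is $\lambda$ in the other cases, since $U$ does not contribute far from the substrate.

**Step 3 (Conclusion).** Let $r\to\infty$ in (7.6) and use Step 1.

Without the substrate, we get $\mathcal G\le\gamma\le w$. By Lemma 7.1, $\gamma=w$ and $E$ is a single grain $E_i$. By Wulff's theorem, $E$ is a translate of $|W|^{-1/3}RW$, where $R$ represents $\omega_i$.

For films, the alternative $(b_n)_3/\ell_n\to\infty$ would give $\mathcal G\le\gamma\le w_\theta<w$, which contradicts Lemma 7.1(1). So $b_n\in\mathcal L$ and $\mathcal G_\theta\le\gamma\le w_\theta$. By Lemma 7.1(2), $\gamma=w_\theta$, and $E=E_0$ is a horizontal translate of $|W_\theta|^{-1/3}W_\theta$.

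Together with Proposition 6.3, this proves both energy expansions. Consequently Step 2 applies to every subsequence of a sequence of almost minimizers.

Along a further subsequence, one rescaled grain converges to $E$, and $|E|=1$. So $X_n-b_n$ differs in $o(\ell_n^3)$ points from the intersection of the lattice of this grain with $\ell_nE$. Without the substrate, choose a rigid motion that maps this lattice onto $\Lambda$, has rotation part tending to $R^{-1}$, and sends the center of $\ell_nE$ to within a bounded distance of $0$. For films, the lattice is already $\Lambda$ and a translation in $\mathcal L$ suffices. This gives statement 2 of each theorem along the further subsequence. As the original subsequence was arbitrary, it holds for the whole sequence. ∎

## Appendix

The first result is the local inequality of Hales and Ferguson, together with its equality case.

**Theorem A.1** ([13, Theorems 1.6 and 1.7]; [21, Sections 2, 4 and 5]). *There are a constant $r_*\ge2$ and a Borel rule, commuting with translations, that assigns to every saturated packing $Y$ a partition of $\mathbb R^3$ into regions $P$ and real numbers $t(P,y)$, $y\in Y$, with the following properties.*

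1. *$|t(P,y)|\le r_*$. For each $y$, at most $r_*$ regions meet $B(y,1)$ or have $t(P,y)\ne0$. These regions lie in $B(y,r_*)$. They and the numbers $t(P,y)$ are determined by $Y\cap B(y,r_*)$.*
2. *$\sum_yt(P,y)=|P|$ for every $P$.*
3. *$\sum_Pt(P,y)\ge1/\sqrt2$ for every $y$.*
4. *For each $\eta$ there is $c(\eta)>0$ such that $\sum_Pt(P,y)\ge1/\sqrt2+c(\eta)$ whenever $y$ is $\eta$-bad.*

We explain how this statement corresponds to the references, which use balls $B_y$ of radius $1$. The Hales–Ferguson score is a sum $\sum_P\mathrm{sc}(P,y)$ of bounded local weights [21, Sections 2 and 4]. They satisfy
$$\sum_y\mathrm{sc}(P,y)=4\Big|P\cap\bigcup_yB_y\Big|-4\delta_{\rm oct}|P|,$$
where $\delta_{\rm oct}$ is the packing density of the regular octahedron. Put $t(P,y):=(4|P\cap B_y|-\mathrm{sc}(P,y))/(4\delta_{\rm oct})$. This gives statements 1 and 2. The bound $8\,pt$ on the score [13, Theorem 1.6] says exactly that $\sum_Pt(P,y)\ge4\sqrt2$, which is statement 3 after rescaling.

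The score is a continuous function on the compact space of decomposition stars, which record the positions of the nearby centers. At each of its maximum points, the twelve nearest centers form the fcc or hcp pattern [13, Theorem 1.7]. Statement 4 follows by compactness.

**Theorem A.2** ([15] and [14, Section 1.3]; see also [6]). *A nonempty packing in which every particle has twelve neighbors is a Barlow packing.*

**Lemma A.3.** *For every $R$ there is $R'$ such that, if $x\in X$ and all particles in $B(x,R')$ have twelve neighbors, then $X$ agrees with a Barlow packing on $B(x,R)$.*

*Proof.* Suppose that $X_n$ are counterexamples with $x=0$ and $R'=n$. By Theorem A.2, a subsequence converges locally to a Barlow packing $Y$. Each point of $Y$ has only twelve other points within distance $1.3$. So, for large $n$, neighbors in $Y\cap B(0,R+10)$ correspond to neighbors in $X_n$.

The points of $Y$ are the vertices of a face-to-face tiling by regular tetrahedra and octahedra. For the tiles that meet $B(0,R+2)$, the corresponding points of $X_n$ span nearby convex polyhedra with unit edges. By Cauchy's rigidity theorem, each is the image of its tile under a rigid motion close to the identity. Tiles with a common face have the same motion. So $X_n$ agrees on $B(0,R)$ with a congruent copy of $Y$, a contradiction. ∎

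For $q\ge2$ and $R\in(0,\infty]$, let $g_R(z):=|z|^{-6}1_{\{|z|\le R\}}$ and
$$J_q^R:=\sum_{y\in\mathcal L}\big(g_R(y+qh_0e_3)-g_R(y+t_0+qh_0e_3)\big),\qquad J_q:=J_q^\infty.$$
Replacing $t_0$ by $-t_0$ gives the same numbers.

**Lemma A.4.** *We have $J_2>0$. For all large $R$,*
$$J_2^R\ge\tfrac34J_2,\qquad\sum_{q\ge3}(q-2)|J_q^R|\le J_2/100.$$

*Proof.* We have $r^{-6}=\frac1{24}\int_0^\infty t^4e^{-tr}r^{-1}\,dt$. On the plane at height $h>0$, the Fourier transform of $e^{-t|z|}/|z|$ is $2\pi e^{-h\sqrt{t^2+|\xi|^2}}/\sqrt{t^2+|\xi|^2}$. Poisson summation gives, with an absolute $c>0$,
$$J_q=c\sum_{\xi\in2\pi\mathcal L^*}\big(1-\cos(\xi\cdot t_0)\big)\int_0^\infty\frac{t^4\,e^{-qh_0\sqrt{t^2+|\xi|^2}}}{\sqrt{t^2+|\xi|^2}}\,dt>0.$$
The term $\xi=0$ vanishes, and all other $\xi$ satisfy $|\xi|\ge4\pi/\sqrt3$. Hence $J_{q+1}\le e^{-4\pi\sqrt2/3}J_q\le J_q/300$, and so $\sum_{q\ge3}(q-2)J_q<J_2/200$. Finally, $|J_q^R|\le Cq^{-4}$ and $J_q^R\to J_q$ as $R\to\infty$. The claim follows by dominated convergence. ∎

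## References

1. G. Alberti, G. Bellettini, *A non-local anisotropic model for phase transitions: asymptotic behaviour of rescaled energies*, European J. Appl. Math. 9 (1998), 261–284.
2. L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford University Press, 2000.
3. Y. Au Yeung, G. Friesecke, B. Schmidt, *Minimizing atomic configurations of short range pair potentials in two dimensions: crystallization in the Wulff shape*, Calc. Var. Partial Differential Equations 44 (2012), 81–100.
4. L. Bétermin, M. Petrache, *Dimension reduction techniques for the minimization of theta functions on lattices*, J. Math. Phys. 58 (2017), 071902.
5. X. Blanc, M. Lewin, *The crystallization conjecture: a review*, EMS Surv. Math. Sci. 2 (2015), 255–306.
6. K. Böröczky, L. Szabó, *12-neighbour packings of unit balls in $\mathbb E^3$*, Acta Math. Hungar. 146 (2015), 421–448.
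7. M. Cicalese, L. Kreutz, G. P. Leonardi, *Emergence of Wulff-crystals from atomistic systems on the FCC and HCP lattices*, Comm. Math. Phys. 402 (2023), 2931–2978.
8. L. Flatley, F. Theil, *Face-centered cubic crystallization of atomistic configurations*, Arch. Ration. Mech. Anal. 218 (2015), 363–416.
9. I. Fonseca, S. Müller, *A uniqueness proof for the Wulff theorem*, Proc. Roy. Soc. Edinburgh Sect. A 119 (1991), 125–136.
10. I. Fonseca, S. Müller, *Quasi-convex integrands and lower semicontinuity in $L^1$*, SIAM J. Math. Anal. 23 (1992), 1081–1098.
11. M. Friedrich, L. Kreutz, B. Schmidt, *Emergence of rigid polycrystals from atomistic systems with Heitmann–Radin sticky disk energy*, Arch. Ration. Mech. Anal. 240 (2021), 627–698.
12. M. Friedrich, L. Kreutz, U. Stefanelli, *Crystallization in the Winterbottom shape and sharp fluctuation laws*, arXiv:2509.05642.
13. T. C. Hales, *A proof of the Kepler conjecture*, Ann. of Math. 162 (2005), 1065–1185.
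14. T. C. Hales, *Dense Sphere Packings: A Blueprint for Formal Proofs*, Cambridge University Press, 2012.
15. T. C. Hales, *A proof of Fejes Tóth's conjecture on sphere packings with kissing number twelve*, arXiv:1209.6043.
16. R. C. Heitmann, C. Radin, *The ground state for sticky disks*, J. Stat. Phys. 22 (1980), 281–287.
17. M. Kac, G. E. Uhlenbeck, P. C. Hemmer, *On the van der Waals theory of the vapor-liquid equilibrium. I*, J. Math. Phys. 4 (1963), 216–228.
18. L. Kreutz, B. Schmidt, *A note on the Winterbottom shape*, arXiv:2402.03281.
19. L. Kreutz, T. Ziereis, *Emergence of rigid polycrystals from atomistic systems with general interactions*, arXiv:2604.19239.
20. A. Kubin, M. Ponsiglione, *Attractive Riesz potentials acting on hard spheres*, arXiv:2004.06820.
21. J. C. Lagarias, *Bounds for local density of sphere packings and the Kepler conjecture*, Discrete Comput. Geom. 27 (2002), 165–193.
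22. P. Piovano, I. Velčić, *Microscopical justification of solid-state wetting and dewetting*, arXiv:2010.08787.
23. P. Piovano, I. Velčić, *Microscopical justification of the Winterbottom problem for well-separated lattices*, arXiv:2111.13604.
24. F. Theil, *A proof of crystallization in two dimensions*, Comm. Math. Phys. 262 (2006), 209–236.
25. W. L. Winterbottom, *Equilibrium shape of a small particle in contact with a foreign substrate*, Acta Metall. 15 (1967), 303–310.
26. G. Wulff, *Zur Frage der Geschwindigkeit des Wachsthums und der Auflösung der Krystallflächen*, Z. Kristallogr. 34 (1901), 449–530.
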